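\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\renewcommand{\P}{\mathbb P}\renewcommand{\O}{\mathcal O}
\newcommand{\RR}{\mathcal R}\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Cl}{Cl}

\title[Non-equivariant real forms]{Non-equivariant real forms of homogeneous and almost homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

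\begin{abstract}
We prove that if $\SU_2$ acts on a real variety with dense real points, fixing some non-constant regular function and moving another, then the complexified variety has continuum many real forms. Thus every affine homogeneous space of dimension at least $4$ under a complex semisimple group has continuum many real forms. The bound is sharp: for $H$ finite and non-cyclic, all real forms of $\SL_2/H$ are equivariant. For almost homogeneous varieties of complexity at most $1$ with dense real points, under a simple group of rank at least $2$, we show that the number of real forms is finite exactly when all regular functions are constant. For groups of large rank, we also obtain infinitely many homotopy types of real loci.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
A \emph{real form} of a complex variety $Y$ is a real variety $X$ with $X_\C\simeq Y$. Real forms are counted up to isomorphism. For $Y$ quasiprojective, they correspond to the conjugacy classes of \emph{real structures}, that is, of antiregular involutions of $Y$.

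When a linear algebraic group acts on $Y$ with a dense orbit, only finitely many real forms are compatible with a given real form of the group. Moser-Jauslin and Terpereau \cite{MT} gave a method for listing these equivariant forms and applied it to $\SL_2$-threefolds. Lucchini Arteche and Terpereau \cite{LT} proved equivariant finiteness for all varieties of complexity one. In this article we ask how many real forms the equivariant theory misses.

Varieties with infinitely many real forms have so far come from special constructions. Projective examples are due to Lesieutre \cite{Les} and to Dinh, Oguiso and Yu \cite{DOY}, among others; there the number of forms is always countable \cite{DGL}. Dubouloz, Freudenburg and Moser-Jauslin \cite{DFM} found countably many forms of the product of the affine quadric surface with $\A^2$. Bot \cite{Bot} and Bot--Dubouloz \cite{BD} constructed surfaces with uncountably many forms. In the other direction, the affine plane has one real form \cite{Kam} and the affine quadric surface has four \cite{BBP}. The existence of a nontrivial real form of $\A^n$, $n\ge3$, is stated as an open problem in \cite{BBP}.

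We show that, for varieties with a semisimple group action, uncountably many real forms are the rule, and we identify two classes of exceptions.

\subsection{Overview of the article}
All varieties are quasiprojective, geometrically integral and normal.

\subsubsection*{Varieties with an action of $\SU_2$ \emph{(\S~\ref{s3})}}
Our main result requires neither smoothness nor a dense orbit.

\begin{theorem}\label{A}\emph{(\S~\ref{s34})}
Let $X$ be a real variety with $X(\R)$ Zariski dense. Assume that the real algebraic group $\SU_2$ acts on $X$ and that
\[ \R\ \neq\ \O(X)^{\SU_2}\ \neq\ \O(X).\]
Then $X_\C$ has continuum many real forms. They can be chosen birationally diffeomorphic to $X$, that is, isomorphic to $X$ on Zariski open neighborhoods of the real loci.
\end{theorem}

The forms $X_s$ are obtained by regluing the four fibers $t=\pm i,\pm si$ of an invariant function $t$. Each $X_s$ has an associated graded ring with no homogeneous locally nilpotent derivation. From this we deduce that $s$ is algebraic over every field of definition of $X_s$.

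\subsubsection*{Homogeneous and almost homogeneous varieties \emph{(\S~\ref{s4})}}
Among affine homogeneous spaces of dimension at least $3$, only the threefolds studied in \cite{MT} can escape Theorem~\ref{A}, and some of them do.

\begin{theorem}\label{B}\emph{(\S\S~\ref{s41}--\ref{s42})}
Let $Y$ be an affine homogeneous space of dimension at least $3$ under a complex semisimple group.
\begin{enumerate}
\item Unless $Y\simeq\SL_2/H$ with $H$ finite of order at least $3$, the variety $Y$ has continuum many real forms birationally diffeomorphic to its compact form.
\item If $Y=\SL_2/H$ with $H$ finite and non-cyclic, then every real structure on $Y$ is conjugate to an equivariant one. There are exactly four real forms if $H$ is of type $D_n$ or $E_6$, and exactly two if $H$ is of type $E_7$ or $E_8$.
\end{enumerate}
\end{theorem}

Recall that the \emph{complexity} of an action is the codimension of a general orbit of a Borel subgroup. Spherical varieties are those of complexity $0$.

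\begin{theorem}\label{Cth}\emph{(\S~\ref{s43})}
Let $F$ be a real form of a simple complex algebraic group of rank at least $2$, and let $X$ be an $F$-variety with $X(\R)$ Zariski dense.
\begin{enumerate}
\item If $F$ acts nontrivially on $\O(X)$, then $X_\C$ has continuum many real forms.
\item If $X$ is almost homogeneous of complexity at most $1$, then $X_\C$ has finitely many real forms if and only if $\O(X)=\R$.
\end{enumerate}
\end{theorem}

Part (1) applies for instance to nonzero nilpotent orbits, to affine cones over flag varieties, and to $\A^n$ for $n\ge3$.

\begin{remark}
We do not settle the case of $\SL_2/H$ with $H$ cyclic of order at least $3$. We also do not know whether Theorem~\ref{Cth}(2) holds in higher complexity.
\end{remark}

\subsubsection*{Real loci \emph{(\S~\ref{s5})}}
The forms above all have the same real locus. A second construction changes it.

\begin{theorem}\label{D}\emph{(\S~\ref{s53})}
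Let $Y$ be one of the following complex varieties:
\begin{enumerate}
\item $X_\C$, with $F$ and $X$ as in Theorem~\ref{Cth}(1), where $F(\R)$ is non-compact and the proper real parabolic subgroups of $F$ have codimension at least $7$;
\item a semisimple group of dimension at least $10$;
\item $G/H$, with $G$ simple of rank at least $5$ and $H\ne G$ connected and reductive.
\end{enumerate}
Then the order of the torsion subgroup of $H_1(X'(\R),\Z)$ is unbounded as $X'$ ranges over the real forms of $Y$. In particular, the real loci have infinitely many homotopy types.
\end{theorem}

\subsection{Foreword}
Section~\ref{s5} can be read independently of \S\S~\ref{s3}--\ref{s4}. Several of our tools are borrowed. Passing to leading terms of derivations is Makar-Limanov's method \cite{ML}, and we apply it to Popov's filtration \cite{Pop}. The link between derivations of cones and cylinders is from \cite{KPZ}, and the use of the base point of a cylinder over a non-closed field is from \cite{DK}. In \S~\ref{s42} we adapt the arguments of Rentschler \cite{Ren} and Kambayashi \cite{Kam} for the plane; the tame automorphisms of $\SL_2$ itself are studied in \cite{BFL}. Section~\ref{s5} uses Quillen's patching argument \cite{Qui,BCW}.

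\section{Preliminaries}

\subsection{Notation}
We write LND for locally nilpotent derivation. Let $D\neq0$ be an LND of a domain $R\supseteq\mathbb Q$, with kernel $N$. The following facts can be found in \cite{Fre}.
\begin{itemize}
\item Every factor of a nonzero element of $N$ lies in $N$. There is $\sigma\in R$ with $D\sigma\in N\setminus\{0\}$, and then $R_{D\sigma}=N_{D\sigma}[\sigma]$ is a polynomial ring.
\item (Rentschler) If $R=k[x,y]$ with $k$ a field, then $N=k[f]$ for a variable $f$.
\item (Vasconcelos) A derivation which extends $D$ to a domain integral over $R$ is an LND.
\end{itemize}
Let $\deg$ be a degree function on $R$, and let $\partial$ be a derivation for which $e=\sup_f(\deg\partial f-\deg f)$ is finite. Then $\partial$ induces a nonzero derivation $\gr\partial$ of $\gr R$, homogeneous of degree $e$. It is an LND if $\partial$ is.

\subsection{Derivations of the quadric cone}

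\begin{lemma}\label{cyl}\emph{(cf.~\cite{KPZ})}
Let $R$ be a finitely generated $\mathbb N$-graded domain of dimension at least $2$ over a field $R_0$ of characteristic $0$. Let $D\ne0$ be a homogeneous LND with kernel $N$. Then there is a homogeneous $h\in N$ of positive degree such that $(R_h)_0$ is a polynomial ring in one variable over $(N_h)_0$.
\end{lemma}

\begin{proof}
Take $\sigma$ as above and homogeneous. Choose a homogeneous multiple $h\in N$ of $D\sigma$, of positive degree, such that $N_h$ has a homogeneous unit $\eta$ whose degree generates the group of degrees of $N_h$. Then $(R_h)_0=(N_h)_0[\sigma^p\eta^q]$, where $\sigma^p\eta^q$ has degree $0$ and $p>0$ is minimal.
\end{proof}

Let $k$ be algebraically closed of characteristic $0$, and put
\[\RR=k[a,b,c,d]/(ad-bc)=\bigoplus_{n\ge0}k[\alpha_1,\alpha_2]_n\otimes k[\beta_1,\beta_2]_n ,\]
where $(a,b)=\alpha_1\beta$, $(c,d)=\alpha_2\beta$ and $\beta=(\beta_1,\beta_2)$. For a pair $w=(w_1,w_2)$ of positive integers, we grade $\RR$ by giving $\alpha_j\beta$ the degree $w_j$. The surface $S=\Proj\RR$ has a fibration $p\colon S\to\P^1_\beta$. If $w_1=w_2$, then $S=\P^1_\alpha\times\P^1_\beta$.

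\begin{lemma}\label{cone}
Let $N$ be the kernel of a nonzero $w$-homogeneous LND $D$ of $\RR$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $N=k[\ell\beta_1,\ell\beta_2]$, where $\ell=\alpha_2-u(\alpha_1\beta)\alpha_1$ or $\ell=\alpha_1-u(\alpha_2\beta)\alpha_2$. Here $u$ is a binary form, possibly constant or zero, and $\ell\beta$ is $w$-homogeneous.
\item[(b)] Some point of $\P^1_\beta$ is fixed by all graded automorphisms of $\RR$, linear or semilinear over $k$, which preserve $N$ and the fibration $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $w_1\le w_2$. By Lemma~\ref{cyl}, $S$ has an open subset $Z\times\A^1$ whose projection to the curve $Z$ defines a pencil $\pi$ depending only on $N$. A base point of $\pi$ lies on the closure of each general line $\{z\}\times\A^1$, and this closure has only one point outside $Z\times\A^1$. So a base point is unique, and its image under $p$ gives (b).

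Assume now that $\pi$ is a morphism. The surface $S$ is toric of Picard number $2$. Let $\Sigma_j=\{\alpha_j=0\}$ and $\Phi=\{\beta_1=0\}$. If $w_1<w_2$, the divisor of $a^{w_2}/c^{w_1}$ is $n_1\Sigma_1+n\Phi-n_2\Sigma_2$ with $n_1,n,n_2>0$. Since $\Sigma_1\cap\Sigma_2=\varnothing$, we get $\Sigma_1^2<0$, and so $p$ is the only fibration of $S$ over a curve. If $w_1=w_2$, there are exactly two fibrations.

Suppose that $\pi=p$. Then $D$ kills $z=b/a$ and extends to an LND of $k(z)[a,c]$. Its kernel is generated by a $w$-homogeneous variable, which we may take to be $a$ or $c-q(z)a^{j+1}$. The first case gives (a) with $\ell=\alpha_1$. In the second case, write $q(z)\beta_1^j=Q/P$ with $P,Q$ coprime forms in $\beta$, and put $\ell=P\alpha_2-Q\alpha_1^{j+1}$. By Gauss's lemma, the homogeneous elements of $N$ are the products $\ell^nM(\beta)$ with $M$ a form of degree $n(1-\deg P)$. As $N$ has transcendence degree $2$, the form $P$ is constant. This gives (a).

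Finally, let $w_1=w_2$ and let $\pi$ be the other fibration. By symmetry, $N=k[\ell'\alpha_1,\ell'\alpha_2]$ for a linear form $\ell'$ in $\beta$. The zero of $\ell'$ gives (b).
\end{proof}

\section{Varieties with an action of $\SU_2$}\label{s3}

In \S~\ref{s31} we describe the general fibers of the quotient. We construct the forms in \S~\ref{s32}, study their graded rings in \S~\ref{s33}, and distinguish them in \S~\ref{s34}.

\subsection{The general fibers}\label{s31}
Let $X$ be a real $\SU_2$-variety with $X(\R)$ Zariski dense. Put $A=\O(X)$ and $B=A^{\SU_2}$, and assume that $B\ne A$. The field $\Frac A$ is formally real.

\begin{lemma}\label{gen}
There are $0\ne h\in B$, a proper reductive subgroup $H\subset\SL_2(\C)$, and a finite \'etale extension of smooth domains $(B_h)_\C\subseteq B'$, such that $A_h$ is finitely generated and
\[A\otimes_BB'\simeq B'[\SL_2]^H\]
as $B'$-algebras with $\SL_2$-action. Here $\SL_2$ acts on the left and $H$ on the right.
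\end{lemma}

\begin{proof}
Let $A'\subseteq A$ be finitely generated with the same fraction field, and let $A''\supseteq A$ be the ring of an affine open subset of $X$. By generic freeness, $A''_f$ is faithfully flat over $A'_f$ for some $0\ne f\in A'$. Hence $A_f\subseteq A''_f\cap\Frac A'=A'_f$. Choose an invariant inner product on the span of $\SU_2(\R)\cdot f$, and let $h$ be the sum of the squares of an orthonormal basis. Then $0\neq h\in B$. The translates of $f$ generate the unit ideal of $A_h$, so $A_h$ is finitely generated.

The complex orbit of a real point of $\Spec A_h$ is closed, because its real orbit is compact \cite{Bir}. By density, some orbit of maximal dimension is closed. By Luna's slice theorem \cite{Lun}, the quotient map is then an \'etale locally trivial bundle with fiber $\SL_2/H$ over a dense open subset of the base. We conclude by replacing $h$ with a multiple.
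\end{proof}

For $0\ne f\in A$, let $\deg f$ be the largest highest weight in the $\SL_2$-module generated by $f$. The same definition applies after flat base change over $B$. On
\[B'[\SL_2]=B'[a,b,c,d]/(ad-bc-1)\]
it gives the degree in $a,b,c,d$, with graded ring $B'\otimes\RR$ and $w=(1,1)$. In particular $\deg$ is a degree function on $A$.

From now on we also assume $B\ne\R$, and we make the following choices.
\begin{itemize}
\item $E\in\mathfrak{sl}_2(\C)$ is the element acting on $B'[\SL_2]$ as $a\partial_c+b\partial_d$.
\item $u_0\in A_\C$ is a nonzero weight vector of nonzero weight killed by $E$. In $B'[\SL_2]$ it is a binary form in $(a,b)$. Replacing $h$ with a multiple, we assume that its coefficients generate the unit ideal of $B'$. We put $u=u_0^2$ and $m=\deg u\ge2$.
\item $t\in B$ is a non-constant multiple of $hb_1\cdots b_n$, where the $b_j\in B\setminus\{0\}$ generate $B_h$ over $\R[1/h]$. We rescale $t$ so that $\pm i$ are regular values of $t\colon\Spec B'\to\A^1$.
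\item $s>1$ is a real number such that $\pm si$ are also regular values. This excludes finitely many $s$.
\end{itemize}

\subsection{Construction of the forms}\label{s32}
Put $\Lambda=\{\pm i,\pm si\}$, $\Delta=(t^2+1)(t^2+s^2)$, and $\Delta_\lambda=\Delta/(t-\lambda)$ for $\lambda\in\Lambda$. Consider the open subsets $W=\{\Delta\ne0\}$ and $W_\lambda=\{\Delta_\lambda\ne0\}$ of $X_\C$.

For $r\in\C[t,1/\Delta]$, let $e_+(r)$ be the automorphism of $W$ which moves each point $x$ by the one-parameter subgroup of $E$ for the time $r(x)u(x)$. Since $E$ kills $r$ and $u$, the map $e_+$ is a group homomorphism, and $e_+(r)^*=\exp(ruE)$. Define $e_-(r)$ in the same way from the complex conjugates of $u$ and $E$. Set
\[j_\lambda=e_\pm\bigl(1/(t-\lambda)\bigr),\]
where the sign is that of $\operatorname{Im}\lambda$.

Let $Y_s$ be obtained from $W$ by attaching, for each $\lambda\in\Lambda$, a copy of $W_\lambda$ along the open immersion $j_\lambda\colon W\to W\subseteq W_\lambda$. The four charts are preimages of open subsets under $t\colon Y_s\to\A^1$, so $Y_s$ is separated. Complex conjugation on $W$ exchanges $j_\lambda$ and $j_{\bar\lambda}$. Hence it extends to a real structure on $Y_s$.

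\begin{lemma}\label{triv}
The complex varieties $Y_s$ and $X_\C$ are isomorphic.
\end{lemma}

\begin{proof}
We need $\Psi\in\Aut(W)$ such that each $\Psi j_\lambda^{-1}$ extends to an automorphism of $W_\lambda$. Let
\[r_-=\frac1{t+i}+\frac1{t+si},\qquad r_+=\frac{P(t)}{(t-i)(t-si)},\qquad\Psi=e_-(r_-)\,e_+(r_+).\]
Here the polynomial $P$ is chosen so that $r_+$ has residue $1$ at $i$ and $si$, and vanishes to high order at $-i$ and $-si$.

If $\operatorname{Im}\lambda>0$, then $\Psi j_\lambda^{-1}=e_-(r_-)\,e_+(r_+-\frac1{t-\lambda})$, and both factors extend to $W_\lambda$. If $\operatorname{Im}\lambda<0$, then
\[\Psi j_\lambda^{-1}=e_-\bigl(r_--\tfrac1{t-\lambda}\bigr)\circ\bigl(j_\lambda\,e_+(r_+)\,j_\lambda^{-1}\bigr),\]
and the first factor extends. The automorphism $j_\lambda e_+(z)j_\lambda^{-1}$ has the form $x\mapsto g(z,x)\cdot x$, for a morphism $g\colon\A^1\times W\to\SL_2$ with $g(0,x)=1$. If $r_+$ vanishes to sufficiently high order at $\lambda$, the maps $x\mapsto g(\pm r_+(x),x)$ are regular on $W_\lambda$. So the second factor and its inverse extend.
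\end{proof}

Thus $Y_s$ descends to a real form $X_s$ of $X_\C$. Since $\Delta$ has no real zero, $X_s$ is birationally diffeomorphic to $X$. Put
\[A_s=\O(X_s)\subseteq A[1/\Delta],\qquad\GG=\gr A_s,\]
for the filtration induced by $\deg$. Then $\GG_\C$ is a domain and $\GG[1/\Delta]=\gr A[1/\Delta]$. Moreover $\GG_0=B$, because $(A_s)_\C=\Psi^*A_\C$ and $\Psi^*$ is the identity on $B_\C[1/\Delta]$.

\subsection{Rigidity of the graded ring}\label{s33}
We first show that the four reglued fibers become multiple fibers of $\Spec\GG_\C$.

\begin{lemma}\label{mult}
Let $\lambda\in\Lambda$ and $\delta=t-\lambda$. The algebra $\GG_\C[1/h\Delta_\lambda]$ is finitely generated. If $\mathfrak q$ is a height one prime of $\GG_\C$ containing $\delta$, then $\delta\in\mathfrak q^2(\GG_\C)_{\mathfrak q}$.
\end{lemma}

\begin{proof}
By conjugation we may assume $\operatorname{Im}\lambda>0$. Since $h$ divides $t$, no prime containing $\delta$ contains $h\Delta_\lambda$. Put $C=B'[1/\Delta_\lambda]$ and
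\[\widetilde A=\exp(uE/\delta)\,C[\SL_2]\subseteq C[1/\delta][\SL_2].\]
Then $A_s\otimes_BC=\widetilde A^H$. By flatness and the reductivity of $H$, we get $\GG\otimes_BC=(\gr\widetilde A)^H$.

\emph{Step 1: a presentation of $\gr\widetilde A$.} The $C$-algebra $\widetilde A$ is generated by the entries of the vectors
\[v_1=(a,b),\qquad v_2=\delta\,(c,d),\qquad v_3=(c,d)+\delta^{-1}u(v_1)\,v_1,\]
of degrees $1,1,m+1$. They satisfy
\begin{gather*}
\det(v_1,v_2)=\delta,\qquad\det(v_1,v_3)=1,\qquad\det(v_2,v_3)=-u(v_1),\\
\delta v_3-u(v_1)v_1=v_2 .
\end{gather*}
Regard the six entries as weighted variables. In each relation the left side is homogeneous, of higher degree than the right side. Let $J\subset C[v_1,v_2,v_3]$ be the ideal generated by the left sides. We claim that $J$ contains all relations among the leading forms of the six entries.

The quotient by the three determinants is the Segre ring
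\[T=\bigoplus_{n\ge0}C[\alpha_1,\alpha_2,\alpha_3]_n\otimes\C[\beta]_n,\qquad v_j=\alpha_j\beta .\]
The map sending the variables to the leading forms is induced by $\alpha_2\mapsto\delta\alpha_2$ and $\alpha_3\mapsto\delta^{-1}\alpha_1^{m+1}u(\beta)$. On the polynomial ring $C[\alpha,\beta]$, its kernel is generated by $\Theta=\delta\alpha_3-\alpha_1^{m+1}u(\beta)$, because $\alpha_1^{m+1}u(\beta)$ is a non-zero-divisor modulo $\delta$. Now $\Theta$ has degree $1$ for the grading $\deg_\alpha-\deg_\beta$, and the part of degree $-1$ is $\beta_1T+\beta_2T$. So the kernel on $T$ is generated by $\Theta\beta_1$ and $\Theta\beta_2$. This proves the claim.

Write a given $f\in\widetilde A$ as a polynomial of minimal weighted degree in the entries. Its top part is not in $J$, since otherwise the relations would lower the degree. By the claim, this top part maps to the leading form of $f$. Hence $\gr\widetilde A=C[v_1,v_2,v_3]/J$. Its ring of $H$-invariants is finitely generated, and the first assertion follows by faithfully flat descent.

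\emph{Step 2: the multiplicity of $\delta$.} The scheme $\widetilde Z=\Spec\gr\widetilde A$ is integral of dimension $\dim C+3$. On the locus $\delta=v_3=0$, the vectors $v_1,v_2$ are proportional and $u(v_1)=0$. This locus therefore has dimension at most $(\dim C-1)+2$. So $v_3\ne0$ at each codimension one point of $\widetilde Z$ where $\delta$ vanishes. Near such a point $v_1=\rho v_3$ for a regular function $\rho$, and the last relation gives
\[\delta=\rho^{m+1}u_0(v_3)^2 .\]
Thus $\delta$ lies in the square of the maximal ideal at that point.

The group $H$ is finite, a torus, or the normalizer of a torus. It has no nontrivial unipotent element, so it acts freely on $\widetilde Z$ outside the vertex $v_1=v_2=v_3=0$. Hence $\widetilde Z\to\Spec(\GG\otimes_BC)$ is an $H$-torsor outside the image of the vertex, which has codimension $\dim\SL_2/H\ge2$. It follows that $\widetilde Z\to\Spec\GG_\C$ is smooth above $\mathfrak q$, with nonempty fiber. A generic point of this fiber has codimension one, and its maximal ideal is generated by $\mathfrak q$. Faithful flatness gives the second assertion.
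\end{proof}

\begin{proposition}\label{rigid}
The real algebra $\GG$ has no nonzero homogeneous LND.
\end{proposition}

\begin{proof}
Suppose that $D$ is one. We first show that $D(B)=0$. Let $k$ be the fraction field of the kernel of $D$ on $\GG_\C$. Inverting the nonzero elements of this kernel turns $\GG_\C$ into a polynomial ring $k[\sigma]$. By Lemma~\ref{mult}, all roots of $t-i$ and of $t+i$, as polynomials in $\sigma$, are multiple. If $t$ had degree $n>0$ in $\sigma$, each of the two would account for at least $n/2$ roots of $dt/d\sigma$, which has degree $n-1$. So $Dt=0$. Then $D$ kills the factors $h,b_j$ of $t$, and therefore all of $B$.

Let $L$ be a real closure of $\Frac A$. Then $D$ extends to a nonzero LND of $\GG\otimes_BL=\gr(A\otimes_BL)$. By Lemma~\ref{gen}, $\Spec(A\otimes_BL)$ is a homogeneous space under $\SU_{2,L}$. It has a tautological $L$-point; let $H'$ be its stabilizer. Over $L(i)$, the ring $\GG\otimes_BL$ becomes $\RR^{H'}$, and the Galois involution comes from the form $\gr L[\SU_2]$ of $\RR$. This involution preserves both rulings of $\P^1_\alpha\times\P^1_\beta$. It has no fixed point on either factor, because both are the flag variety of the anisotropic group $\SU_{2,L}$.

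If $H'$ is infinite, then $\Proj\RR^{H'}=\P^1_\alpha$. So $\Proj(\GG\otimes_BL)$ is a conic without $L$-points. By Lemma~\ref{cyl} it contains $\A^1_L$, which is absurd.

If $H'$ is finite, then $\Spec\RR\to\Spec\RR^{H'}$ is \'etale outside the vertex. As $\RR$ is normal, $D$ extends uniquely to a derivation of $\RR$. This extension is homogeneous and Galois invariant, and it is an LND by Vasconcelos's theorem. Apply Lemma~\ref{cone} with $w=(1,1)$. In case (a), $\ell$ is a linear form in $\alpha$, whose zero is a Galois fixed point of $\P^1_\alpha$. In case (b) there is a Galois fixed point of $\P^1_\beta$. Both are impossible.
\end{proof}

\subsection{Fields of definition}\label{s34}

\begin{proposition}\label{field}
If $X_s\simeq X_0\times_{k_0}\R$ for a variety $X_0$ over a subfield $k_0\subseteq\R$, then $s$ is algebraic over $k_0$.
\end{proposition}

\begin{proof}
Otherwise there is a $k_0$-derivation $\partial$ of $\R$ with $\partial s=1$. Extend it to $A_s=\O(X_0)\otimes_{k_0}\R$ by letting it kill $\O(X_0)$, and to $(A_s)_\C$ by $\partial i=0$. For each $f\in A_s$, the elements $\partial^nf$ span a finite-dimensional real vector space, so their degrees are bounded.

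\emph{Step 1: $\partial$ preserves the filtration.} Let $e=\sup(\deg\partial f-\deg f)$ over $0\neq f\in A_s$. Then $e\ge0$ because $\partial s=1$. Also $e<\infty$, because $\partial$ preserves $\R$ and extends to $A[1/h\Delta]$, whose graded ring is finitely generated over $\R$. If $e>0$, the boundedness of $\deg\partial^nf$ shows that $\gr\partial$ is an LND of $\GG$, contrary to Proposition~\ref{rigid}. So $e=0$. Thus $\partial B\subseteq B$, and $\gr\partial$ agrees with $\partial$ on $B=\GG_0$.

\emph{Step 2: for $\lambda\in\Lambda$, the element $\delta=t-\lambda$ divides $\partial\delta$.} Let $\mathfrak p\subset B_\C$ be a minimal prime over $\delta$. Choose a prime $\mathfrak q\subseteq\mathfrak p\oplus(\GG_\C)_{>0}$ minimal over $\delta$. Then $\mathfrak q\cap B_\C=\mathfrak p$, and $\mathfrak q$ has height one by Krull's theorem in $\GG_\C[1/h\Delta_\lambda]$. Lemma~\ref{mult} and the Leibniz rule give $\partial\delta\in\mathfrak q\cap B_\C=\mathfrak p$. The ring $B_\C/(\delta)=(B_h)_\C/(\delta)$ is reduced, since $\lambda$ is a regular value. Hence $\partial\delta=g_\lambda\delta$ with $g_\lambda\in B_\C$.

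\emph{Step 3: $g_\lambda$ is constant.} Let $k_1$ be the algebraic closure of $k_0$ in $\C$, and choose a normal projective compactification of $X_0\times_{k_0}k_1$. Let $\nu$ be the order along one of its boundary divisors, extended to $\C$. Write $\delta=\sum c_jf_j$, with the $f_j$ defined over $k_1$ and the $c_j\in\C$ linearly independent over $k_1$. Then $\nu(\delta)=\min\nu(f_j)$ and $\partial\delta=\sum(\partial c_j)f_j$. So $\nu(g_\lambda)\ge0$. Having no pole on the compactification, $g_\lambda$ is constant.

Taking $\lambda=\pm i$, we get $\partial t=g_i(t-i)=g_{-i}(t+i)$. Since $t$ is not constant, $\partial t=0$. Taking $\lambda=si$, we then get $-i=g_{si}(t-si)$, which is impossible.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{A}:} Every real variety is defined over a countable subfield of $\R$. By Proposition~\ref{field}, each isomorphism class contains $X_s$ for only countably many $s$. So the $X_s$ fall into continuum many classes.\qed

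\section{Homogeneous and almost homogeneous varieties}\label{s4}

We prove the two parts of Theorem~\ref{B} in \S\S~\ref{s41}--\ref{s42}, and Theorem~\ref{Cth} in \S~\ref{s43}.

\subsection{Affine homogeneous spaces}\label{s41}
\mbox{}

\noindent\emph{Proof of Theorem~\ref{B}(1):} Write $Y=G/H$. By Matsushima's criterion $H$ is reductive. Choose maximal compact subgroups $H_c\subseteq G_c$ of $H$ and $G$. The compact form $X$ of $Y$ is the quotient of the corresponding real algebraic groups. It is smooth and has a real point, so $X(\R)$ is Zariski dense. The group $G_c$ is generated by images of $\SU_2$, and one of them acts nontrivially on $\O(X)$.

If this action has a non-constant invariant, Theorem~\ref{A} applies. Otherwise Lemma~\ref{gen} gives $Y\simeq\SL_2/H'$, and $H'$ is finite because $\dim Y\ge3$. If $H'\subseteq\{\pm1\}$, then $X\simeq\SU_2/H'$. We then apply Theorem~\ref{A} to the action by conjugation, which fixes the square of the trace.\qed

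\subsection{The threefolds $\SL_2/H$ with $H$ non-cyclic}\label{s42}
Let $H\subset\SL_2(\C)$ be finite and non-cyclic. It has no fixed point on $\P^1$, and we may assume that it is stable under complex conjugation \cite[\S~5.2]{MT}. Write $v_1=(a,b)$ and $v_2=(c,d)$ for the rows of a matrix. We consider the following groups.
\begin{itemize}
\item $\Omega$ consists of the regular and antiregular automorphisms of the variety $\SL_2$ which normalize the group $H$ of right translations.
\item $\Omega_1\subset\Omega$ consists of the maps $g\mapsto lgn$ and $g\mapsto l\bar gn$, with $l\in\SL_2(\C)$ and $n\in N_{\SL_2}(H)$.
\item $\Omega_2\subset\Omega$ is the stabilizer of the subring $\C[a,b]$, and $\Omega_{12}=\Omega_1\cap\Omega_2$.
\item $V\subset\Omega_2$ is the vector space of the maps $(v_1,v_2)\mapsto(v_1,v_2+u(v_1)v_1)$, with $u\in\C[a,b]^H$ and $u(0)=0$.
\end{itemize}

\begin{lemma}\label{amal}
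We have $\Omega_2=V\rtimes\Omega_{12}$ and $\Omega=\Omega_1*_{\Omega_{12}}\Omega_2$.
\end{lemma}

\begin{proof}
\emph{Step 1: the group $\Omega_2$.} An element $\varphi\in\Omega_2$ induces a regular or antiregular automorphism of $\A^2$ normalizing $H$. By Jung's theorem, an automorphism of degree greater than $1$ contracts the line at infinity to a point, and this point would be fixed by $H$. So the induced map is affine, and it fixes the unique $H$-fixed point $0$. Modulo $\Omega_{12}$, we may thus assume that $\varphi$ is the identity on $\C[a,b]$.

Then $\varphi$ commutes with $H$. It acts on the fibers of the $\mathbb G_a$-torsor $\SL_2\to\A^2\setminus\{0\}$ by affine maps with constant linear part. If this constant were not $1$, the fixed points would form a section, which is impossible since $\A^2\setminus\{0\}$ is not affine. So $\varphi$ is the translation by an element of $\C[a,b]^H$. This proves the first equality.

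\emph{Step 2: $\Omega_1$ and $\Omega_2$ generate $\Omega$.} Let $\varphi\in\Omega$. Then $N=\varphi^*\C[a,b]$ is the kernel of an $H$-invariant LND $D$. It suffices to move $N$ to $\C[a,b]$ using $\Omega_1$ and $V$.

Expand functions on $\SL_2$ in the basis of monomials not divisible by $ad$. The \emph{support} of a function is the set of bidegrees in $(v_1,v_2)$ that occur. Every pair $w$ of positive integers defines a filtration with graded ring $\RR$, and $\gr_wD$ is an $H$-invariant LND. Case (b) of Lemma~\ref{cone} is excluded. So the $w$-leading form of each element of $N$ has the form $\ell^nP(\beta)$, where $\ell$ is as in (a) and depends only on $w$. The form $u$ occurring in $\ell$ is $H$-invariant.

Fix a non-constant $f\in N$. For general $w$, its leading form has a single bidegree, so it lies on a coordinate axis. This leaves two possibilities.

The first is that the support of $f$ lies on one axis. After exchanging the rows by an element of $\Omega_1$, we have $f\in\C[a,b]$. Then $\ell=\alpha_1$ for every $w$, and so $N\subseteq\C[a,b]$. Equality holds because $N$ is algebraically closed in $\C[\SL_2]$ and has transcendence degree $2$.

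The second is that the support contains $(m,0)$ and $(0,n)$, with $m,n>0$, and lies on or below the segment joining them. Take $w=(n,m)$. Up to exchanging the rows, the leading form of $f$ is $(\alpha_2-u(\alpha_1\beta)\alpha_1)^nP(\beta)$. The substitution $v_2\mapsto v_2+u(v_1)v_1$ lies in $V$ or in $\Omega_1$. It preserves the $w$-filtration and changes the leading form to $\alpha_2^nP(\beta)$. It thus lowers the degree of $f$ in $v_1$ and keeps its degree in $v_2$. We conclude by induction on the sum of these degrees.

\emph{Step 3: there are no other relations.} View $\varphi\in\Omega$ as a matrix of polynomials in $g$ or in $\bar g$. Since $H$ acts irreducibly on $\C^2$, all nonzero linear combinations of the entries of the $j$-th row have the same degree $d_j$. A binary form of degree $k$ is a product of linear forms, so its value on the first row has degree $kd_1$.

If $d_1\ge d_2$, composing on the left with an element of $\Omega_2\setminus\Omega_{12}$ therefore keeps $d_1$ and makes $d_2>d_1$. If $d_2>d_1$, composing with an element of $\Omega_1\setminus\Omega_{12}$ keeps $\max(d_1,d_2)$ and restores $d_1\ge d_2$. So a reduced word containing a letter from $\Omega_2\setminus\Omega_{12}$ has degree greater than $1$, and is not the identity.
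\end{proof}

\noindent\emph{Proof of Theorem~\ref{B}(2):} Since $\SL_2(\C)$ is simply connected, the group of regular and antiregular automorphisms of $\SL_2/H$ is $\Omega/H$. By Lemma~\ref{amal}, it is the amalgam of $\Omega_1/H$ and $\Omega_2/H$. An involution in an amalgam is conjugate into a factor \cite[I.4.3]{Ser}. Since $V$ is a vector space, an involution of $\Omega_2/H$ is conjugate into $\Omega_{12}/H$. So every real structure is conjugate into
\[\Omega_1/H=\bigl(\PGL_2(\C)\times N_{\SL_2}(H)/H\bigr)\rtimes\Z/2\Z ,\]
whose antiregular involutions are the equivariant real structures. Killing $V$ defines a retraction $\Omega/H\to\Omega_1/H$, so distinct classes remain distinct. The number of real forms is therefore
\[|H^1(\R,\PGL_2)|\cdot|H^1(\R,N_{\SL_2}(H)/H)| .\]
The first factor is $2$. By \cite[\S~5.2]{MT}, the second is $2$ in types $D_n,E_6$ and $1$ in types $E_7,E_8$.\qed

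\subsection{The finiteness criterion}\label{s43}
\mbox{}

\noindent\emph{Proof of Theorem~\ref{Cth}:} (1) The only absolutely simple real Lie algebra with an abelian maximal compact subalgebra is $\mathfrak{sl}_2(\R)$. So there is a nontrivial homomorphism $\SU_2\to F$. Since $F$ acts on $\O(X)$ with finite kernel, $\SU_2$ acts nontrivially. Suppose that $\O(X)^{\SU_2}=\R$. By Lemma~\ref{gen}, $\Spec\O(X_\C)$ is then an affine homogeneous space of $F_\C$ of dimension at most $3$. So the compact form of $F_\C$ acts with finite kernel on a connected manifold of dimension at most $3$. This forces $\dim F\le6$, which is false. Hence Theorem~\ref{A} applies.

(2) If $\O(X)\ne\R$, then $F$ acts nontrivially on $\O(X)$ and (1) applies. Assume that $\O(X)=\R$, and put $Y=X_\C$. An almost homogeneous variety of complexity at most $1$ without non-constant units has finitely generated class group and Cox ring. This is a consequence of Knop's theorem \cite{Kn93}; see \cite[\S~4.3.1]{ADHL} and \cite[\S~3.1]{Vez}. The degree $0$ part of the Cox ring is $\C$. So all spaces of sections on $Y$ are finite-dimensional, and the effective cone in $\Cl(Y)_\R$ is rational polyhedral, of full dimension, and contains no line.

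The group generated by $\Aut(Y)$ and the real structure permutes the primitive generators of the extremal rays. It therefore acts on $\Cl(Y)$ through a finite group. Hence there is a very ample line bundle on $X$ whose class is $\Aut(Y)$-invariant. It embeds $X$ as a locally closed subvariety of some $\P^n_\R$. It also identifies $\Aut(Y)$ with the subgroup of $\PGL_{n+1}(\C)$ stabilizing the closure $\overline Y$ and the boundary $\overline Y\setminus Y$. This is a linear algebraic group defined over $\R$, so $H^1(\R,\Aut(Y))$ is finite \cite{BS}.\qed

\section{Real loci}\label{s5}

We now reglue along a real fiber. In \S~\ref{s51} we give a condition under which the complex variety is unchanged. We apply it to a local model in \S~\ref{s52}, and insert this model into varieties with a group action in \S~\ref{s53}.

\subsection{A patching lemma}\label{s51}
Let $X$ be a real affine variety, let $t\in\O(X)$ be non-constant, and put $W=\{t\ne0,1\}$. Let $\psi\in\Aut(W)$ preserve $t$. Gluing each point $x\in W\subseteq\{t\ne1\}$ to $\psi(x)\in\{t\ne0\}$ gives a real variety $X_\psi$, affine over $\A^1$.

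\begin{lemma}\label{patch}
Suppose that there is an algebraic family $(\psi_\tau)_{\tau\in\A^1_\C}$ of automorphisms of $W_\C$ preserving $t$, with $\psi_0=\mathrm{id}$ and $\psi_1=\psi$. Then $X_\psi$ is a real form of $X_\C$.
\end{lemma}

\begin{proof}
The family $\psi_{\tau+z}\psi_\tau^{-1}$ and its inverse are congruent to the identity modulo $z$. So, for $n$ large, they extend to $\{t\ne1\}$ when $z$ is replaced by a multiple of $t^n$, and to $\{t\ne0\}$ when $z$ is replaced by a multiple of $(1-t)^n$. Choose $p\in\C[t]$ with $t^n\mid p$ and $(1-t)^n\mid 1-p$. Then $\psi_p$ extends to the first chart and $\psi\psi_p^{-1}$ to the second. The maps $\psi_p^{-1}$ and $\psi\psi_p^{-1}$ glue to an isomorphism $X_\C\to(X_\psi)_\C$.
\end{proof}

\subsection{The local model}\label{s52}

\begin{proposition}\label{seed}
For each $k\ge1$, there is a real form $Z_k$ of $\A^7_\C$ such that $H_1(Z_k(\R),\Z)$ is finite and surjects onto $\Z/(16k+1)$.
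\end{proposition}

\begin{proof}
\emph{Step 1: a quadric.} Consider the matrices $M=\left(\begin{smallmatrix}z&-y\\x&z\end{smallmatrix}\right)$, with determinant $q=z^2+xy$. The group $\SL_2$ acts on them, preserving $q$, by $g*M=gMg^\dagger$, where $\dagger$ exchanges the two diagonal entries. The real surface $q=1$ deformation retracts onto the circle of rotation matrices $R_\phi$.

Choose $\theta_\tau\in\SL_2(\C[\tau])$ with $\theta_0=1$ and $\theta_1=\operatorname{diag}(i,-i)$. For $q\ne0$, put
\[\widetilde M=M\begin{pmatrix}1&yz/q\\0&1\end{pmatrix},\qquad\gamma_\tau(M)=\widetilde M\,\theta_\tau\,\widetilde M^{-1}\theta_\tau^{-1}\in\SL_2 .\]
The matrix $\widetilde M$ is scalar modulo $x$, so $\gamma_\tau\equiv1$ modulo $x$. Moreover $\gamma_0=1$, the map $\gamma_1$ is real, and for $q>0$ the loop $\gamma_1(\sqrt q\,R_\phi)$ is homotopic to $R_{2\phi}$ in $\SL_2(\R)$.

Let $Q$ be the quadric of pairs $(M,M')$ with $\det M+\det M'=1$, and let $t=\det M$. On $\{t\ne0,1\}$, define
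\begin{gather*}
\kappa_\tau(M,M')=(M,\gamma_\tau(M)*M'),\qquad\kappa'_\tau(M,M')=(\gamma_\tau(M')*M,M'),\\
\psi_\tau=\kappa'_\tau\kappa_\tau^k,\qquad\psi=\psi_1 .
\end{gather*}
Let $e$ and $e'$ be the classes of the circles of rotations in the two factors. They form a basis of the first homology of the connected real region $0<t<1$. The real set $\{\det M<1\}$ is star-shaped. Hence the region $t<1$ has first homology $\Z e'$ and $e$ vanishes there, and symmetrically for $t>0$. Since $R_{2\phi}*1=R_{4\phi}$, the map $\kappa_1$ sends $(e,e')$ to $(e+4e',e')$, and symmetrically for $\kappa_1'$. So $\psi_*e=(16k+1)e+4ke'$. By Mayer--Vietoris, $H_1(Q_\psi(\R),\Z)$ is cyclic of order $16k+1$, generated by the class $e$ in the chart $t>0$.

\emph{Step 2: lifting to $\A^7$.} Let $Z=\A^7$, with coordinates $x,x',w_1,\dots,w_4,r$. The formulas
\begin{align*}
z&=1+xw_1+x'w_2,&y&=-(z+1)w_1-z'w_3+x'r,\\
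z'&=xw_3+x'w_4,&y'&=-(z+1)w_2-z'w_4-xr
\end{align*}
define a morphism $Z\to Q$. Over $t\ne1$, they identify $Z$ with the subvariety of $Q\times\A^4$ given by the two equations on the left. Indeed, on that subvariety $x=x'=0$ forces $t=1$, and for $(x,x')\ne0$ the equation of $Q$ determines a unique regular $r$.

As $\gamma_\tau\equiv1$ modulo $x$, the map $\kappa_\tau$ replaces $x',z'$ by $x'+x\xi$, $z'+x\zeta$, with $\xi,\zeta$ regular. It lifts to $Z$ over $t\ne0,1$ by fixing $w_2,w_4$ and setting
\[w_1\mapsto w_1-\xi w_2,\qquad w_3\mapsto w_3+\zeta-\xi w_4 .\]
The map $\kappa'_\tau$ lifts in the same way, fixing $w_1,w_3$. The lifts are the identity for $\tau=0$ and are real for $\tau=1$. By Lemma~\ref{patch}, $Z_k=Z_\psi$ is a real form of $\A^7_\C$. It maps to $Q_\psi$.

The class $e$ is represented by the loop $(R_\phi,R_{\pi/2})/\sqrt2$. On this loop $x'\ne0$, so it lifts to a loop in $Z_k(\R)$ with $w_1=w_3=0$. Hence $H_1(Z_k(\R),\Z)$ surjects onto $\Z/(16k+1)$. Finally, $Z_k(\R)$ is the fixed locus of an involution of $\C^7$, so it is $\mathbb F_2$-acyclic by Smith theory. Its first homology is finitely generated, hence finite.
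\end{proof}

\subsection{Inserting the local model}\label{s53}

\begin{lemma}\label{insert}
Let a real unipotent group $U$ of dimension $n\ge7$ act on a real variety $X$. Let $f\in\O(X)^U$ with $X_f(\R)\ne\varnothing$, and suppose that there is a $U$-equivariant morphism $v\colon X_f\to U$. Then, for each $k$, there is a real form $X'$ of $X_\C$ such that $Z_k(\R)$ is a retract of $X'(\R)$.
\end{lemma}

\begin{proof}
Identify $U$ with $\A^n_\R$, with the identity at the origin. We have $X_f\simeq U\times v^{-1}(0)$. Choose complex coordinates on $Z_k\times\A^{n-7}$ centered at a real point. After a linear change, its real structure is $y\mapsto\omega(\bar y)$, where $\omega\in\Aut(\A^n_\C)$ fixes $0$ and has differential $\mathrm{id}$ there. The family $\omega_z(y)=z^{-1}\omega(zy)$ is polynomial in $z$, with $\omega_0=\mathrm{id}$. So the product $\nu(z,y)=\omega_z(y)\,y^{-1}$, computed in $U_\C$, is the identity for $z=0$.

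For $m$ large, the maps $\nu(f^m,v)$ and $\rho=f^mv$ are therefore regular on all of $X_\C$. Put
\[\mu(x)=\nu\bigl(f(\bar x)^m,v(\bar x)\bigr)\cdot\bar x .\]
On $X_f$, we have $\rho(\mu(x))=\omega(\overline{\rho(x)})$, and $\mu$ acts on the factor $v^{-1}(0)$ by complex conjugation. So $\mu$ is a real structure on $X_\C$. For the corresponding form $X'$, the map $\rho$ is a real morphism $X'\to Z_k\times\A^{n-7}$. It restricts to an isomorphism on the $U_\C$-orbit of any real point of $v^{-1}(0)$, so it has a real section.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{D}:} The homology of a retract is a direct summand. By Proposition~\ref{seed}, it suffices to find $U$, $f$ and $v$ as in Lemma~\ref{insert}.

(1) We follow Knop's proof \cite{Kn94} of the local structure theorem. Let $P_0=SM_0U_0$ be a minimal real parabolic subgroup of $F$. Here $S\ne1$ is a maximal split torus, $M_0$ is connected and anisotropic, and $U_0$ is the unipotent radical. The torus $S$ acts nontrivially on $\O(X)$, hence on $\O(X)^{U_0}$ by highest weight theory. Choose a nonzero finite-dimensional $M_0$-stable subspace of $\O(X)^{U_0}$ on which $S$ acts by a nontrivial character. Let $f$ be the sum of the squares of a basis which is orthonormal for an $M_0(\R)$-invariant inner product. Then $f\ne0$ is a $P_0$-eigenvector of nontrivial weight $\chi$. The stabilizer $P$ of the line $\R f$ is a proper real parabolic subgroup, so its unipotent radical $U$ has dimension at least $7$.

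Sending $x\in X_f$ to the linear form $\xi\mapsto(\xi f)(x)/f(x)$ on $\operatorname{Lie}F$ defines a $U$-equivariant morphism. It takes values in the affine space of linear forms restricting to $d\chi$ on $\operatorname{Lie}P$, which has dimension $\dim U$. Over $\C$, this space contains the weight $\chi$, whose stabilizer is a Levi subgroup of $P$. Orbits of unipotent groups on affine varieties are closed, so the space is a $U$-torsor. It has a real point, and we obtain $v$.

(2) Take the split real form of the group. Let $U=U^-\times U^+$ be the product of two opposite maximal unipotent subgroups, acting on the left and on the right. Let $f$ be an equation for the complement of the big cell $U^-TU^+$. A semisimple group of dimension at least $10$ has at least four positive roots, so $\dim U\ge8$.

(3) By (2) we may assume $H\ne1$. Let $\sigma_c$ be a compact real structure of $G$ preserving $H$. There is $g\in H^{\sigma_c}$ whose image in the adjoint group of $G$ has order $2$. Composing $\sigma_c$ with conjugation by $g$ gives a non-compact real form $F$ of $G$ for which $H$ is real. Thus $G/H$ has an $F$-equivariant real form with a real point.

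Outside type $A$, all proper parabolic subgroups in rank at least $5$ have codimension at least $8$. In type $A_n$, the group $F$ is isogenous to some $\SU(p,q)$. Its maximal real parabolic subgroups are the stabilizers of isotropic $j$-planes, with $1\le j\le(n+1)/2$. They have codimension $j(2n+2-3j)\ge9$. So (1) applies.\qed

\end{document}
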